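\documentclass[11pt]{article}

\usepackage{amsthm,amsmath,amssymb}
\usepackage[mathcal]{euscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Af}{{\mathbb A}}
\newcommand{\Pp}{{\mathbb P}}
\newcommand{\Aa}{{\mathcal A}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\id}{{\rm id}}
\newcommand{\inv}{^{-1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\ACF}{ACF}

\title{A Riemann Existence Theorem for Zariski Geometries}
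\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction and Background}

This paper describes all ample Zariski geometries of dimension one, each up
to finitely many points. Over $\C$ the description is as follows. Let
$\pi:X\to U$ map a bare set onto a smooth algebraic curve, with fibres of
constant finite size. A \emph{connection} on $X$ assigns to each path $\gamma$
in $U$ a bijection $A_\gamma$ between the fibres over its ends. Constant paths
receive the identity, but $A_\gamma$ need not be invariant under homotopy and
need not respect concatenation. The relations on $X$ which lie over algebraic
varieties and are preserved by $A$ define topologies on the powers of $X$, and
so a structure $X_A$. We prove that {\em every transitive connection over a
complete curve makes $X_A$ an ample Zariski geometry}. Over an affine curve
the same holds when the preserved relations have removable singularities
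(Theorem~\ref{thm:zar}). Conversely, {\em every ample Zariski geometry becomes
one of these structures when a finite set is removed} (Theorem~\ref{thm:ret}
and Corollary~\ref{cor:all}). Both statements hold over every algebraically
closed field, with pairs of places in the role of paths. The classical Riemann
existence theorem is the flat case, and a geometry is very ample exactly when
the connection we attach to it is flat (Corollary~\ref{cor:flat}).

Suppose that a finite abelian group acts simply transitively on the fibres, as
happens for every double cover. For such covers of a complex curve we obtain
{\em a complete classification up to isomorphism} (Theorem~\ref{thm:ab}). The
invariants are a group $R$ of algebraic families of divisors on $U$ and a class
in the first cohomology of a complex of singular chains attached to $R$.

The motivation is a gap in the theorem of Hrushovski and Zilber
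\cite{HZ0,HZ}. Very ample Zariski geometries are algebraic curves. Ample ones
are shown there to be finite covers of curves, and some of them are not
interpretable in any algebraically closed field. The announcement \cite{HZ0}
ends by suggesting that the geometry of the cover comes from that of the
curve, and says that no precise statement is known. The examples of \cite{HZ}
are built from extensions of groups acting on a curve. Zilber \cite{Zil2}
proposed that this is essentially the only source, and found gauge fields with
non-zero curvature as limits of these examples. Solanki, Sustretov and Zilber
\cite{SSZ} studied a different cover, attached to the quantum harmonic
oscillator, in order to understand how ample differs from very ample. Our
results supply the precise statement, and show that each geometry is itself a
gauge field with finite structure group. They also show that group actions,
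and even correspondences, do not account for all covers
(Proposition~\ref{prop:surface}).

The paper is arranged as follows. Section 2 defines $X_A$, and section 3
verifies the Zariski axioms for it. Section 4 analyses the definable sets of
an arbitrary Zariski cover. Its main points are that a definable relation
extends over any smooth variety, and that the irreducible closed sets are
governed by finite \'etale covers. Section 5 constructs the connection.
Section 6 classifies abelian covers. Section 7 computes the invariants for
free group actions and decides which of the resulting covers are interpretable
in an algebraically closed field.

Several of the methods have precedents. Specializations, the counting argument
of Lemma~\ref{lem:disjoint} and the use of a cone in
Proposition~\ref{prop:trace} are adapted from \cite{HZ,Zil1}. The study of a
finite cover through its kernel, and of an abelian kernel through its dual,
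comes from Ahlbrandt and Ziegler \cite{AZ}; see \cite{EIM}. Cohomological
obstructions to interpretability appear in \cite{SSZ} and in work of Sustretov
\cite{Su}, which builds on Hrushovski's groupoids \cite{Hr}. Efem and Zilber
\cite{EZ} lift specializations to a class of covers satisfying an assumption
they call ``continuous connections''. Their use of the word differs from ours.
The chain complex of section 6 is modelled on the singular homology of Suslin
and Voevodsky \cite{SV}. We do not describe the finitely many fibres that are
removed, and the cohomological classification is proved only for abelian
covers over $\C$.

\section{The structures $X_A$}

Throughout, $k$ is an algebraically closed field and $U$ is a smooth
irreducible curve over $k$. Varieties are reduced and separated, may be
reducible, and are identified with their $k$-points. By de Jong's theorem
\cite[Theorem 4.1]{dJ}, every irreducible variety is the image of a smooth
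irreducible quasi-projective variety under a proper generically finite
morphism. We call such a morphism a \emph{smooth alteration}.

A \emph{Zariski geometry} \cite{HZ} is an infinite set $X$ with a Noetherian
topology on each $X^n$ such that:
\begin{enumerate}
\item[(Z0)] maps whose coordinates are projections or constants are
continuous, and diagonals are closed;
\item[(Z1)] a projection of an irreducible closed set contains a non-empty
open subset of its closure;
\item[(Z2)] $X$ is irreducible, and for closed $Z\subseteq X^n\times X$ the
fibres $Z(a)\neq X$ have bounded finite size;
\item[(Z3)] for irreducible closed $Z$, each component of $Z\cap\{x_i=x_j\}$
has dimension at least $\dim Z-1$.
\end{enumerate}
We regard $X$ as a structure with a predicate for each closed set, and use the
following facts from \cite{HZ} (see also \cite{Ma}). The structure has
quantifier elimination and is strongly minimal. Dimension is Morley rank.
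Products of irreducible closed sets are irreducible. For irreducible closed
$Z,Z'\subseteq X^n$, each component of $Z\cap Z'$ has dimension at least
$\dim Z+\dim Z'-n$ (the \emph{dimension theorem}). Finally, $X$ is
\emph{ample} if and only if it is not locally modular.

\begin{definition}
A \emph{Zariski cover} of $U$ of degree $d$ is a Zariski geometry $X$ with a
map $\pi:X\to U$, all of whose fibres have size $d$, such that each
$\pi:X^n\to U^n$ is continuous and closed, and the set
$\{(x,y):\pi(x)=\pi(y),\ x\neq y\}$ is closed.
\end{definition}

\begin{proposition}\label{prop:hz}
Every ample Zariski geometry has a cofinite subset which is a Zariski cover of
an open subset of $\Pp^1$ over some algebraically closed field.
\end{proposition}

\begin{proof}
By \cite[Theorem B]{HZ} (Theorem 2 of \cite{HZ0}) there is a surjection $\pi$
onto a projective line which, off a finite set, is continuous and closed on
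each Cartesian power. By strong minimality almost all fibres have the same
finite size. The set $\{\pi(x)=\pi(y)\}$ has dimension one, so its other
components meet the diagonal in a finite set. Remove the exceptional fibres.
\end{proof}

We next fix a notion of path. If $k=\C$, a \emph{path} in a variety $W$ may be
taken to be a continuous map $[0,1]\to W(\C)$. For arbitrary $k$ we use a field
$F\supseteq k$, specified below, with two $k$-places
$p_0,p_1:F\to k\cup\{\infty\}$. A path is then a point $\gamma\in W(F)$ which
has a centre $\gamma(i)\in W$ under each $p_i$, and the constant paths are the
$k$-points. In both cases paths can be composed with morphisms, a path in a
product is a pair of paths, and the following hold.
\begin{enumerate}
\item[(P1)] The Zariski closure $\bar\gamma$ of a path is connected and
contains both ends. If $f\gamma=g\gamma$ for morphisms $f,g$, then $f=g$ on
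$\bar\gamma$. We call $\gamma$ \emph{dense} if $\bar\gamma=W$.
\item[(P2)] There is a family of paths $\gamma_\alpha$ in irreducible
varieties $W_\alpha$ such that any finitely many distinct members form a dense
path in the product. Every irreducible variety with an ordered pair of points
occurs $|k|$ times, up to isomorphism, as
$(W_\alpha,\gamma_\alpha(0),\gamma_\alpha(1))$.
\item[(P3)] Along a finite surjective morphism of smooth irreducible curves, a
path lifts with any prescribed initial point.
\end{enumerate}
Property (P1) is clear. For (P2), list the triples
$(W_\alpha,w_{\alpha,0},w_{\alpha,1})$ with the required repetitions. Over
$\C$, let $\gamma_\alpha$ be given on $[\frac13,\frac23]$, in \'etale
coordinates at a smooth point, by $z_j=\epsilon_\alpha\exp(c_{\alpha j}t)$,
where the real numbers $c_{\alpha j}$ are linearly independent over $\Q$.
These exponentials are algebraically independent. In the general case, define
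$F$ to be an algebraic closure of the fraction field of
$\bigotimes_\alpha k(W_\alpha)$, let $p_i$ extend the evaluation map
$\bigotimes_\alpha\OO_{W_\alpha,w_{\alpha,i}}\to k$, and let $\gamma_\alpha$ be
the generic point of $W_\alpha$. Property (P3) is path lifting for branched
covers in the first case, and follows from finite flatness in the second.

Let $\pi:X\to U$ be a map of sets with fibres $X_a$ of size $d$. For
$a\in U^n$ write $X_a=\prod_iX_{a_i}$, and for $Z\subseteq X^n$ write
$Z_a=Z\cap X_a$.

\begin{definition}
A \emph{connection} $A$ on $X$ is a choice of a bijection
$A_\gamma:X_{\gamma(0)}\to X_{\gamma(1)}$ for each path $\gamma$ in $U$, equal
to the identity when $\gamma$ is constant. Along paths in $U^n$ it acts
coordinatewise.

Let $u:W\to U^n$ be a morphism. A \emph{relation over} $(W,u)$ is a family $Y$
of subsets $Y_w\subseteq X_{u(w)}$, $w\in W$. Its \emph{trace} is
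$\tr Y=\bigcup_wY_w$. It is \emph{parallel} if
\[ A_{u\gamma}(Y_{\gamma(0)})=Y_{\gamma(1)} \]
for every path $\gamma$ in $W$. The \emph{closed sets} of $X_A$ are the traces
of parallel relations for which $u$ is proper.

The connection is \emph{transitive} if the only parallel relations over
$(U,\id)$ are the empty and the full one. It is \emph{regular} if, for all
$(W,u)$ with $W$ smooth and irreducible, every parallel relation over a dense
open subset of $W$ extends to a parallel relation over $W$.
\end{definition}

In section 6 we shall also allow a non-empty set $\Aa$ of connections in place
of $A$, with ``parallel'' meaning parallel for every member. Everything in
sections 2 and 3 holds in that generality, with the same proofs.

\begin{remark}\label{rem:par}
Parallel relations are stable under pullback along morphisms $W'\to W$, under
Boolean operations, and under adding, permuting or projecting away
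coordinates. The relation $x_i=x_j$ is parallel if $u_i=u_j$, and $x_i=c$ is
parallel if $u_i$ is constant. If $W$ is connected and $Y$ is parallel, then
the size of $Y_w$ is constant, by (P2). Hence {\em an inclusion between
parallel relations over a connected variety holds everywhere once it holds at
one point}. If moreover $u$ is constant, then $Y_w$ itself is constant.
\end{remark}

\begin{lemma}\label{lem:z0}
The closed sets of $X_A$ are stable under finite unions and intersections and
satisfy {\rm(Z0)}. Each $\pi:X^n\to U^n$ is continuous and closed, and
$\{\pi(x)=\pi(y),\ x\neq y\}$ is closed.
\end{lemma}

\begin{proof}
Unions come from disjoint unions of varieties, and intersections from fibre
products over $U^n$. The preimage of $\tr Y$ under a map $X^m\to X^n$ as in
(Z0) is the trace of a parallel relation over $W\times_{U^n}U^m$. Equality and
inequality are parallel over the diagonal of $U^2$. The full relation over a
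closed $V\subseteq U^n$ has trace $\pi\inv(V)$. Finally $\pi(\tr Y)$ is the
image under $u$ of a union of connected components of $W$.
\end{proof}

\section{Zariski Structure}

\subsection{Topology}

In this subsection $A$ is an arbitrary connection.

\begin{lemma}\label{lem:descent}
Let $Z\subseteq X^n$ be closed and $V\subseteq U^n$ closed and irreducible.
There are an irreducible $W$, a proper surjection $u:W\to V$, a parallel
relation $Y$ over $(W,u)$ and a dense open $V^\circ\subseteq V$ such that
$Y_w\subseteq Z_{u(w)}$ for all $w$, with equality when $u(w)\in V^\circ$.
\end{lemma}

\begin{proof}
Write $Z\cap\pi\inv(V)=\tr Y'$, where $Y'$ is parallel over a variety $W'$
proper over $V$. After adding a copy of $V$ with the empty relation, $W'$ maps
onto $V$. Put $r=d^n$. On the $r$-fold fibre power of $W'$ over $V$, the
relation $Y_{(w_1,\dots,w_r)}=\bigcup_jY'_{w_j}$ is parallel. Among the
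irreducible components which map onto $V$, let $W$ be one on which $Y$ has the
largest size. Let $V^\circ$ be the complement of the images of the components
which do not map onto $V$. For $v\in V^\circ$ we have $|Z_v|\le r$, so
$Z_v=Y_t$ for some point $t$ over $v$. By the choice of $W$, $|Z_v|\le|Y_w|$
for $w\in W$, and equality follows.
\end{proof}

\begin{lemma}\label{lem:dense}
Let $Y$ be parallel over $(W,u)$, with $W$ irreducible and $u$ not necessarily
proper. If a closed set $Z$ contains $Y_w$ for all $w$ in a dense open subset
of $W$, then it contains $\tr Y$.
\end{lemma}

\begin{proof}
Let $V$ be the closure of $u(W)$, and take $W'$, $Y'$ from
Lemma~\ref{lem:descent} for $Z$ and $V$. Some irreducible component $T$ of
$W\times_VW'$ maps onto $W$. The inclusion $Y\subseteq Y'$ holds at a general
point of $T$, hence on all of $T$.
\end{proof}

Say that two closed sets have the same \emph{germ} over $V$ if their fibres
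agree over a dense open subset of $V$. By Lemma~\ref{lem:descent}, applied also
with the complement of $Y$, the germs over $V$ form a Boolean algebra, and each
has fibres of generically constant size. The algebra is therefore finite. If
the germ of $Z$ is an atom, then by Lemma~\ref{lem:dense} the set $\tr Y$ of
Lemma~\ref{lem:descent} is the smallest closed set whose germ contains that
atom. We call it a \emph{sheet over} $V$.

\begin{proposition}\label{prop:sheets}
If $W$ is irreducible, $u$ is proper with image $V$ and $Y$ is parallel, then
$\tr Y$ is a union of sheets over $V$. The closed sets form a Noetherian
topology on $X^n$. Its irreducible closed sets are the sheets, and a sheet
over $V$ has dimension $\dim V$.
\end{proposition}

\begin{proof}
The set $\tr Y$ contains the sheets given by the atoms of its germ, and is
contained in their union by Lemma~\ref{lem:dense}. So every closed set is a
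finite union of sheets. A proper closed subset of a sheet $S$ over $V$ has
empty germ over $V$, and is therefore a finite union of sheets over proper
subvarieties of $V$. Thus $S$ is irreducible. Induction on $\dim V$ gives the
descending chain condition and $\dim S\le\dim V$. Since $\pi(S)=V$, the set
$S$ contains a sheet over each irreducible closed $V'\subseteq V$, whence
$\dim S\ge\dim V$.
\end{proof}

\subsection{The axioms}

\begin{theorem}\label{thm:zar}
Let $A$ be a transitive connection on $\pi:X\to U$. Suppose that $U$ is
complete or that $A$ is regular. Then $X_A$ is an ample Zariski geometry and a
Zariski cover of $U$. It is complete if $U$ is.
\end{theorem}

\begin{proof}
(Z1). A projection $\pr Z\subseteq X^m$ of a sheet $Z$ is the trace of a
parallel relation $Y$ over some $(W,u)$ with $W$ irreducible. If $U$ is
complete, then so is $W$, and $\pr Z$ is closed.

Suppose that $A$ is regular, and let $V$ be the closure of $u(W)$. Compactify
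the graph of $u$ over an affine open subset of $W$, take a smooth alteration,
and keep the part lying over $U^m$. This gives a smooth irreducible $W_1$,
proper over $V$, and a dense open $W_1^\circ\subseteq W_1$ which maps over $V$
onto a dense open subset of $W$. The pullback of $Y$ to $W_1^\circ$ extends to
a parallel relation $Y_1$ over $W_1$. By two applications of
Lemma~\ref{lem:dense}, $\tr Y_1$ is the closure of $\pr Z$. Over a dense open
$V^\circ\subseteq V$, every irreducible component of a fibre of $W_1\to V$
meets $W_1^\circ$, for reasons of dimension. As $Y_1$ is constant on such a
component, $\pr Z$ contains $\tr Y_1\cap\pi\inv(V^\circ)$.

(Z2). Let $S$ be a sheet over $U$, and take $W,u,Y,U^\circ$ from
Lemma~\ref{lem:descent}. Replacing $W$ by the normalization of a closed
irreducible curve in it that dominates $U$, we may assume that $W$ is a smooth
curve finite over $U$. We still have $\tr Y=S$, by minimality of $S$. Given
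$v\in U$, choose a path $\gamma$ from $v$ to a point $v'\in U^\circ$. By (P3),
$A_\gamma(Y_w)=S_{v'}$ for every $w$ over $v$. So $Y_w$ depends only on $u(w)$
and equals $S_{u(w)}$. By (P3) again, $S$ is parallel over $(U,\id)$, and
transitivity gives $S=X$. Hence $X$ is irreducible and its proper closed
subsets are finite.

Now let $Z=\tr Y\subseteq X^n\times X$, with $Y$ over $(W,u)$, and let
$a\in X^n$. The set $Z(a)$ is the trace of a parallel relation over the fibre
of $(u_1,\dots,u_n)$ above $\pi(a)$. Each connected component of this fibre
contributes either infinitely many points or at most $d$. The number of
components is bounded independently of $a$.

(Z3). Let $Z=\tr Y$ be a sheet over $V$, with $W$ irreducible and $u:W\to V$
proper and surjective. Let $x\in Y_w$ satisfy $x_i=x_j$. Take the Stein
factorization $W\xrightarrow{q}W'\xrightarrow{h}V$. The condition $h_i=h_j$ is
locally one equation, so its locus has a component $D$ through $q(w)$ with
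$\dim D\ge\dim V-1$. Let $D'$ be a component of $q\inv(D)$ which maps onto $D$,
and choose $w'\in D'$ with $q(w')=q(w)$. The fibres of $q$ are connected, so
$Y_{w'}=Y_w$. Thus $x$ lies in the trace of the parallel relation
$Y\cap\{x_i=x_j\}$ over $D'$. This trace is contained in $Z\cap\{x_i=x_j\}$,
and is a union of sheets over $h(D)$, which have dimension $\dim D$. As $x$ was
arbitrary, (Z3) follows.

By Lemma~\ref{lem:z0}, $X_A$ is a Zariski cover. It interprets $U$ with its
algebraic structure, hence the field $k$, so it is ample.
\end{proof}

\section{Definable sets in a Zariski cover}

In this section $\pi:X\to U$ is an arbitrary Zariski cover. The field $k$ and
all varieties over it are interpreted in $X$. Let $X^*$ be a sufficiently
saturated and homogeneous elementary extension, and let $\Omega$ be its field.
Definable sets and their extensions to $X^*$ are denoted by the same letter.
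Generic points are generic over $k$, or over $X$. Morley rank is invariant
under finite-to-one maps, so $\dim Z=\dim\pi(Z)$ for closed $Z$.

\subsection{Lifts of places}

By a \emph{place} we mean a $k$-place $p:\Omega\to k\cup\{\infty\}$, with
valuation ring $\OO$. Any point of an irreducible variety is the image of any
generic point under some place. A \emph{lift} of $p$ is a map
$\varphi:\pi\inv(U(\OO))\to X$ which satisfies $\pi\varphi=p\pi$ and preserves
all closed relations.

\begin{lemma}\label{lem:lift}
Every place has a lift, and lifts are bijective on fibres. For irreducible
closed $V\subseteq U^n$, every component of $\pi\inv(V)$ maps onto $V$.
\end{lemma}

\begin{proof}
Let $x$ be a finite tuple over $U(\OO)$ and $Z$ the smallest closed set
containing it. Since $\pi(Z)$ is closed, some point of $Z$ lies over
$p(\pi(x))$. Fibres are finite, so compactness gives a lift. It is injective
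on fibres because inequality within fibres is closed, and is then bijective.

Let $z$ lie over $v\in V$, and choose a place sending a generic point $\eta$
of $V$ to $v$. Then $z=\varphi(x)$ for some $x$ over $\eta$. The smallest
closed set containing $x$ is irreducible, contains $z$ and maps onto $V$. Apply
this to a point $z$ which lies on only one component.
\end{proof}

By quantifier elimination, a definable subset of $\pi\inv(V)$ therefore agrees
over a dense open subset of $V$ with a union of components. In particular
definable subsets of $U^n$ are constructible. So $\Omega$ is a pure field, and
the generic points of an irreducible variety are conjugate over $X$. It also
follows that the preimage of a hypersurface has pure codimension one. By the
dimension theorem, intersecting an irreducible closed set with such a preimage
lowers the dimension at any point by at most one.

\begin{lemma}\label{lem:disjoint}
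If $W\subseteq U^n$ is smooth, irreducible and locally closed, the irreducible
components of $\pi\inv(W)$ are pairwise disjoint.
\end{lemma}

\begin{proof}
Let $V$ be the closure of $W$ and $m=\dim V$. For a component $Z$ of
$\pi\inv(V)$, let $e=e(Z)$ be the number of its points over a generic point of
$V$. We claim that $|Z_w|\le e$ for $w\in W$.

Suppose that $z_0,\dots,z_e\in Z_w$ are distinct. As $W$ is smooth, the
diagonal of $V^{e+1}$ is cut out near $(w,\dots,w)$ by $em$ hypersurfaces.
Intersect $Z^{e+1}$ successively with their preimages. We obtain an
irreducible closed $S\subseteq Z^{e+1}$ through $(z_0,\dots,z_e)$, of dimension
at least $(e+1)m-em=m$, which lies over the diagonal. Hence $S$ maps onto the
diagonal. Its generic point consists of $e+1$ points of $Z$ over one generic
point of $V$, and they are distinct because the $z_i$ are. This contradiction
proves the claim.

The numbers $e(Z)$ add up to $d^n$, and the sets $Z_w$ cover the $d^n$ points
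of $X_w$. So these sets are disjoint.
\end{proof}

\subsection{Horizontal relations}

\begin{definition}
A relation $Y$ over $(W,u)$ is \emph{horizontal} if it is definable and
$\varphi(Y_a)=Y_{p(a)}$ for every place $p$, every lift $\varphi$ of $p$ and
every $a\in W(\OO)$.
\end{definition}

Horizontal relations are stable under pullback, Boolean operations and
projections. Over an irreducible $W$, lifts carry the generic fibre
bijectively to every other fibre. So an inclusion between horizontal relations
holds everywhere once it holds at one point, generic or not.

Let $W$ be smooth and irreducible. A \emph{chart} of $(W,u)$ is an \'etale
morphism $f:W'\to W$, where $W'\subseteq U^N$ is smooth, irreducible and
locally closed, such that $uf$ is the projection to the first $n$ coordinates.
Finitely many charts cover $W$. Indeed, embed an affine neighbourhood of $w$ in
$\Af^r$ with $w\mapsto0$. Choose an open $U'\subseteq U$ and an \'etale map
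\begin{equation}\label{eq:h}
h:U'\to\Af^1\quad\text{with $0$ in its image}.
\end{equation}
Take a suitable component of the preimage in $(U')^r$, and embed it in
$U^{n+r}$ by the graph of $u$. The \emph{cylinder} of $Y$ on a chart is the
set of $x\in\pi\inv(W')$ with $(x_1,\dots,x_n)\in Y_{f(\pi(x))}$.

\begin{proposition}\label{prop:extend}
Let $W$ be smooth and irreducible.
\begin{enumerate}
\item If the cylinders of $Y$ on charts covering $W$ are closed and open in
the sets $\pi\inv(W')$, then $Y$ is horizontal.
\item A definable relation over a dense open subset of $W$ agrees generically
with a unique horizontal relation over $W$.
\end{enumerate}
\end{proposition}

\begin{proof}
1. Definability is clear. The ring $\OO$ is henselian with residue field $k$,
so a point $a\in W(\OO)$ lifts to an $\OO$-point of some chart. There
$\varphi$ is a bijection of fibres which preserves both the cylinder and its
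complement.

2. On a chart $W'$, the cylinder agrees generically with a union of components
of $\pi\inv(W')$. This union is closed and open by Lemma~\ref{lem:disjoint},
hence horizontal by 1. Its generic fibre depends only on the first $n$
coordinates, so the same is true of every fibre. We obtain a horizontal
relation over $(W',uf)$. For two charts $W',W''$, the resulting relations agree
generically on each component of $W'\times_WW''$, hence everywhere. They
therefore descend to a relation over $W$, which is horizontal by 1.
\end{proof}

The next statement says that closed sets acquire no extra points over the
singularities of their projections.

\begin{proposition}\label{prop:trace}
Let $V\subseteq U^n$ be irreducible and closed, $Z$ a component of
$\pi\inv(V)$, and $u:W\to V$ a smooth alteration. Let $Y$ be the horizontal
relation over $W$ which agrees generically with $(Z_{u(w)})_w$. Then
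$\tr Y=Z$.
\end{proposition}

\begin{proof}
Lifts preserve $Z$, so $\tr Y\subseteq Z$. Let $z\in Z$ lie over $v$, and put
$m=\dim V$. Embed $W$ as a closed subvariety of $V\times\Pp^r$ and let
$B\subseteq V\times\Af^{r+1}$ be the cone over it. This is irreducible of
dimension $m+1$ and contains $V\times\{0\}$. Off $V\times\{0\}$ it is a
$\mathbb G_m$-bundle over $W$.

Pull $B$ back to $V\times(U')^{r+1}$ by the map (\ref{eq:h}), and choose
$a\in(U')^{r+1}$ over $0$. Let $B'$ be the closure in $U^{n+r+1}$ of a
component which contains $V\times\{a\}$. Let $B^\circ\subseteq B'$ be the part
of this component lying off the zero section. It is smooth, it is open and
dense in $B'$, and it dominates $W$.

Choose $o\in X_a$. The irreducible set $Z\times\{o\}$ lies in a component $S$
of $\pi\inv(B')$, and $\dim S=m+1$. The projection of $S$ to $X^n$ is
irreducible, lies in $\pi\inv(V)$ and contains $Z$, so it equals $Z$. Choose
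$m$ hypersurfaces of $U^n$ whose intersection with $V$ has $v$ as an isolated
point. Cutting $S$ with their preimages gives an irreducible closed subset
through $(z,o)$ of positive dimension. Its projection to $U^n$ is $\{v\}$, so
its projection to $X^n$ is $\{z\}$. Since $h$ has finite fibres, it contains a
point $(z,y)$ lying over some $b\in B^\circ$.

By Lemma~\ref{lem:disjoint}, $S$ is horizontal over $B^\circ$. Its projection
to the first $n$ coordinates is generically contained in the pullback of $Y$,
hence is contained in it everywhere. So $z\in Y_w$, where $w$ is the image of
$b$.
\end{proof}

\subsection{Monodromy}

Let $K=\Aut(X^*/X\cup\Omega)$. It preserves each fibre of $\pi$, and is normal
in $\Aut(X^*/X)$. Since $X^*$ is algebraic over $\Omega$, two tuples are
$K$-conjugate exactly when they have the same type over $X\cup\Omega$.

\begin{lemma}\label{lem:indep}
Let $a_1,\dots,a_r$ be finite tuples from $U(\Omega)$ such that the fields
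$k(a_i)$ are algebraically independent over $k$. Given $g_1,\dots,g_r\in K$,
some $g\in K$ agrees with $g_i$ on the fibres over $a_i$ for every $i$.
\end{lemma}

\begin{proof}
It is enough to treat the case $g_2=\dots=g_r=1$. Let $x$ enumerate the fibres
over $a_1$ and $y$ those over the other $a_i$. Suppose that $(x,y)$ and
$(g_1x,y)$ are not $K$-conjugate. Then
\[ \exists c\in\Omega^l\ \big(\psi(x,y,c)\wedge\neg\psi(g_1x,y,c)\big) \]
holds for some formula $\psi$ over $X$. The tuple $y$ is independent from
$(x,g_1x)$ over the model $X$, so it may be replaced in this formula by a
tuple from $X$. Then $x$ and $g_1x$ are not $K$-conjugate, which is absurd.
\end{proof}

A horizontal relation over a smooth irreducible variety is \emph{simple} if
its generic fibre is a single $K$-orbit.

\begin{proposition}\label{prop:etale}
For each $(W,u)$ with $W$ smooth and irreducible, there is a connected finite
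\'etale cover $W_0\to W$ over which the full relation is a disjoint union of
simple relations.
\end{proposition}

\begin{proof}
Let $\eta$ be generic in $W$. Each $K$-orbit in $X^*_{u(\eta)}$ is definable
over $X\cup\Omega$ and has finitely many conjugates over $X\cup\{\eta\}$. The
field $\Omega$ is pure, stably embedded and eliminates imaginaries. So all the
orbits are definable over a finite normal extension $L$ of $k(\eta)$. Let
$\tilde W$ be the normalization of $W$ in $L$ and $G=\Aut(L/k(\eta))$. By
Proposition~\ref{prop:extend} the orbits extend to simple relations over the
smooth locus of $\tilde W$, and these partition the full relation.

The group $G$ permutes them by pullback. Let $G_0$ be the kernel of this
action. If $\tau\in G$ fixes a smooth point, then $\tau^*Y$ and $Y$ agree at
that point and so are equal. As $\tilde W$ is smooth in codimension one, $G_0$
contains the inertia group of every prime divisor. Let $W_0$ be the
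normalization of $W$ in the maximal separable subextension of
$L^{G_0}/k(\eta)$. Then $W_0\to W$ is unramified in codimension one, hence
\'etale by purity of the branch locus \cite[X.3.1]{SGA1}. The fibres of
$\tilde W\to W_0$ are the $G_0$-orbits. So the simple relations descend to
definable relations over a dense open subset of $W_0$, and these extend over
$W_0$ by Proposition~\ref{prop:extend}.
\end{proof}

\section{The existence theorem}

A connection on a Zariski cover is \emph{adapted} if, over every smooth
irreducible variety, its parallel relations are exactly the horizontal ones.

\begin{theorem}\label{thm:ret}
Every Zariski cover $X$ of $U$ has an adapted connection. Any adapted
connection $A$ is regular and transitive, and $X=X_A$.
\end{theorem}

\begin{proof}
A \emph{task} is a tuple $t=(W,u,Y,w_0,w_1,x_0,x_1)$, where $Y$ is a simple
relation over $(W,u)$ and $x_i\in Y_{w_i}$. Up to isomorphism there are at most
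$|k|$ tasks. Assign to them distinct members $\gamma_t$ of the family in (P2),
with $\gamma_t$ running from $w_0$ to $w_1$ in $W$. We look for bijections
$A_\gamma$ such that:
\begin{enumerate}
\item[(a)] $A_{u\delta}(Y_{\delta(0)})=Y_{\delta(1)}$ whenever $Y$ is
horizontal over a smooth irreducible $(W,u)$ and $\delta$ is a path in $W$;
\item[(b)] $A_{u\gamma_t}(x_0)=x_1$ for each task $t$.
\end{enumerate}
When $W$ is a point, (a) says that constant paths receive the identity. Each
condition involves finitely many of the $A_\gamma$, and each $A_\gamma$ ranges
over a finite set. By compactness it suffices to satisfy finitely many
conditions.

The paths occurring in these conditions form one path $\delta$ in the product
of the varieties involved. Let $T=\bar\delta$. It is connected, and by (P2) one
of its irreducible components dominates the product of the varieties of the
tasks involved. Choose points $\delta(0)=s_0,s_1,\dots,s_l=\delta(1)$ and
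components $T_j$ containing $s_{j-1}$ and $s_j$, with $T_{j_0}$ dominating that
product for some $j_0$. Let $\eta_j$ be a generic point of $T_j$. Let
$\varphi_j$ and $\varphi_j'$ be lifts of places which send $\eta_j$ to
$s_{j-1}$ and to $s_j$, and let $g_j\in K$. For each morphism $v:T\to U$ we
have bijections
\[ X_{v(s_{j-1})}\xrightarrow{\ \varphi_j\inv\ }X^*_{v(\eta_j)}
\xrightarrow{\ g_j\ }X^*_{v(\eta_j)}\xrightarrow{\ \varphi_j'\ }X_{v(s_j)} . \]
For the coordinate maps $v$ occurring in our conditions, define $A_{v\delta}$
to be the composite over $j=1,\dots,l$. This is well defined, because
$v\delta=v'\delta$ implies $v=v'$ on $T$. Lifts and elements of $K$ preserve
horizontal relations, so the conditions of type (a) hold for any choice of the
$g_j$.

Take $g_j=1$ for $j\neq j_0$. For a task $t$, let $\eta_t$ be the image of
$\eta_{j_0}$ in its variety $W$. Transport $x_0$ forwards and $x_1$ backwards
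to the fibre over $\eta_t$. We get two points of $Y_{\eta_t}$, which are
$K$-conjugate because $\eta_t$ is generic and $Y$ is simple. The $\eta_t$ are
independent. So Lemma~\ref{lem:indep} gives one element $g_{j_0}$ satisfying
all the conditions of type (b). This constructs $A$.

By (a), horizontal relations are parallel. Conversely, let $Z$ be parallel over
a smooth irreducible $W$, and take $W_0$ from Proposition~\ref{prop:etale}. By
(b), if the pullback of $Z$ to $W_0$ contains one point of a simple relation,
it contains all of it. So this pullback is a union of simple relations, and
$Z$ is definable. By Proposition~\ref{prop:extend}, $Z$ agrees generically with
a horizontal relation. Both are parallel, so they are equal. Thus $A$ is
adapted.

Now let $A$ be any adapted connection. It is regular by
Proposition~\ref{prop:extend}. Each irreducible closed set $Z$ of $X$ is a
component of $\pi\inv(V)$, where $V=\pi(Z)$. By Propositions~\ref{prop:trace}
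and~\ref{prop:sheets}, $Z$ is a union of sheets of $X_A$ over $V$. Conversely,
a sheet $S$ over $V$ is the trace of a parallel relation over a smooth variety,
by de Jong's theorem, and so is definable in $X$. Its germ over $V$ therefore
contains the germ of some component $Z$ of $\pi\inv(V)$. Since the germ of $S$
is an atom, $Z=S$. Hence $X=X_A$. Finally, a parallel relation over $(U,\id)$
and its complement are both closed in the irreducible space $X$, so $A$ is
transitive.
\end{proof}

Combining this with Proposition~\ref{prop:hz} and Theorem~\ref{thm:zar}, we
obtain the description announced in the introduction.

\begin{corollary}\label{cor:all}
Up to removal of finite sets, the ample Zariski geometries are exactly the
structures $X_A$, where $A$ is a regular transitive connection over an open
subset of a projective line.
\end{corollary}

From now on $k=\C$ and paths are continuous. A connection is \emph{flat} if
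$A_{\sigma_{02}}=A_{\sigma_{12}}A_{\sigma_{01}}$ for the edges of every
singular $2$-simplex $\sigma$. A flat connection is the path lifting of a
finite covering space, which is an algebraic curve by the classical Riemann
existence theorem \cite[XII.5.1]{SGA1}. Its parallel relations are the unions
of connected components of the varieties $W\times_{U^n}X^n$. So the closed sets
of $X_A$ are then the Zariski closed sets of the powers of this curve.

\begin{corollary}\label{cor:flat}
Let $A$ be adapted to a Zariski cover $X$ of a complex curve. Then $X$ is very
ample if and only if $A$ is flat.
\end{corollary}

\begin{proof}
If $A$ is flat, then $X$ is a smooth algebraic curve, which is very ample
\cite{CH}. If $X$ is very ample, it is a smooth curve over an algebraically
closed field by \cite[Theorem A]{HZ}. An infinite field interpreted in an
algebraically closed field is definably isomorphic to it
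\cite[Theorem 4.15]{Po}. So $X^*$ is in the definable closure of
$X\cup\Omega$, and $K$ is trivial. By Proposition~\ref{prop:etale}, $X$ has $d$
disjoint parallel sections over a finite \'etale cover of $U$. Simplices lift
to that cover, so $A$ is flat.
\end{proof}

\begin{remark}
Proposition~\ref{prop:extend} conflicts with the last corollary of \cite{SSZ},
which we have not used. For even $N$, the creation operator of that paper is a
bijection $X_a\to X_{a+1}$ which changes sign with the choice of $\sqrt a$.
Suppose that the structure were a Zariski cover over an open
$U\subseteq\Af^1$, and choose $n\ge1$ with $\pm n\in U$. Composing $2n$ steps
gives a definable bijection $X_{a-n}\to X_{a+n}$ over an open part of the
smooth curve $y^2=\prod_{j=-n}^{n-1}(a+j)$. Its horizontal extension is
generically disjoint from its own pullback under $y\mapsto-y$, hence disjoint
from it everywhere. But the two agree at the point $a=y=0$. A multiplicative
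version of the oscillator, which is a Zariski geometry, appears in
Remark~\ref{rem:examples}.
\end{remark}

\section{Abelian covers}

Let $\Lambda$ be a finite abelian group and
$\Lambda^\vee=\Hom(\Lambda,\Q/\Z)$. A \emph{$\Lambda$-cover} of $U$ is a
Zariski cover with an action of $\Lambda$ which is simply transitive on fibres
and has closed graphs. Isomorphisms are required to commute with $\pi$ and with
$\Lambda$. Every Zariski cover of degree two is a $\Z/2$-cover. We may identify
the underlying set with $U\times\Lambda$. A connection commuting with $\Lambda$
is then a singular cochain $A\in C^1(U;\Lambda)$, acting by
$\lambda\mapsto\lambda+A(\gamma)$.

For smooth irreducible $W$, let $\Div(W)$ be the group of finite formal sums
$D=\sum\chi_iu_i$ of morphisms $u_i:W\to U$ with coefficients
$\chi_i\in\Lambda^\vee$. For a singular simplex $\sigma$ in $W$, put
\[ D_*\sigma=\sum\chi_i\cdot(u_i\sigma)\in C_*(U;\Lambda^\vee). \]

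\begin{definition}
A \emph{relation module} $R$ is a choice of subgroups $R(W)\subseteq\Div(W)$
such that:
\begin{enumerate}
\item[(R1)] $R(W)$ contains $\chi u$ whenever $u$ is constant;
\item[(R2)] $f^*R(W)\subseteq R(W')$ for every morphism $f:W'\to W$;
\item[(R3)] if $f$ is dominant and $f^*D\in R(W')$, then $D\in R(W)$.
\end{enumerate}
The chains $D_*\sigma$ with $D\in R(W)$, for varying $W$, form a subcomplex
$C_*(R)$ of $C_*(U;\Lambda^\vee)$; sums are obtained from products of
varieties. We put
\[ H^1(R)=H^1\big(\Hom(C_*(R),\Q/\Z)\big). \]
For $c\in H^1(R)$, the pair $(R,c)$ is \emph{transitive} if, for each
$\chi\neq0$ with $\chi\cdot\id\in R(U)$, there is a loop $\gamma$ in $U$ with
$c(\chi\gamma)\neq0$.
\end{definition}

Given $R$ and a $1$-cocycle $z$ on $C_*(R)$, let $\Aa(R,z)$ be the set of all
cochains
\[ A\in C^1(U;\Lambda)=\Hom(C_1(U;\Lambda^\vee),\Q/\Z) \]
which extend $z$. It is non-empty because $\Q/\Z$ is injective. A constant
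path is the boundary of a constant $2$-simplex, so by (R1) its members are
connections. Let $X(R,z)$ be the structure on $U\times\Lambda$ defined by this
set of connections.

\begin{theorem}\label{thm:ab}
The assignment $(R,[z])\mapsto X(R,z)$ is a bijection from the transitive pairs
to the isomorphism classes of $\Lambda$-covers of $U$.
\end{theorem}

For $(W,u)$ with $W$ smooth and irreducible, put
\[ M_u=\Big\{\chi\in(\Lambda^\vee)^n:\sum\chi_iu_i\in R(W)\Big\},\qquad
H_u=M_u^\perp\subseteq\Lambda^n . \]
These groups are unchanged by dominant base change. The formula
$z_u(\gamma)(\chi)=z\big(\sum\chi_i\cdot(u_i\gamma)\big)$ defines a $1$-cocycle
on $W$ with values in $\Hom(M_u,\Q/\Z)=\Lambda^n/H_u$. It makes
$W\times\Lambda^n/H_u$ a covering space $P_u$ of $W$.

\begin{lemma}\label{lem:abpar}
The $\Aa(R,z)$-parallel relations over $(W,u)$ are the preimages in
$W\times\Lambda^n$ of the unions of connected components of $P_u$. The set
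$\Aa(R,z)$ is regular, and it is transitive if and only if $(R,[z])$ is.
\end{lemma}

\begin{proof}
For every path $\gamma$ and every $A\in\Aa(R,z)$, the tuple $(A(u_i\gamma))_i$
lies in the coset $z_u(\gamma)$. So the relations described are parallel. For
the converse it suffices, by (P2), to show that for dense $\gamma$ the whole
coset is obtained as $A$ varies. Since $\Q/\Z$ is injective, this amounts to
the following: if $D\in\Div(W)$ and $D_*\gamma\in C_1(R)$, then $D\in R(W)$.

Write $D_*\gamma=D'_*\gamma'$ with $D'\in R(W')$, and let $T$ be the closure of
$(\gamma,\gamma')$ in $W\times W'$. By (P1), $D$ and $D'$ have the same
pullback to $T$. Some component of $T$ dominates $W$. Apply (R2) and (R3) to
its smooth locus.

A connected covering of $W$ stays connected over a dense Zariski open subset,
which gives regularity. Transitivity means that $P_\id$ is connected, that is,
that no non-zero $\chi\in M_\id$ annihilates its monodromy.
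\end{proof}

\begin{lemma}\label{lem:compare}
Let $\Aa$ be a regular transitive set of connections. In the Zariski cover
$X_\Aa$, a parallel relation over a smooth irreducible variety is horizontal.
Conversely, a horizontal relation becomes parallel after some dominant base
change.
\end{lemma}

\begin{proof}
Let $Y$ be parallel, and let $W'$ be a chart with closure $V$. Pull the
cylinder back to a smooth alteration of $V$ and extend it by regularity. The
trace is closed, and meets $\pi\inv(W')$ in the cylinder. The same applies to
the complement of $Y$, so $Y$ is horizontal by Proposition~\ref{prop:extend}.
If $Y$ is horizontal, its cylinder on a chart agrees generically with a closed
set. Apply Lemma~\ref{lem:descent} to that set, restrict to a suitable smooth
open subset, and project to the first $n$ coordinates.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ab}]
By Lemma~\ref{lem:abpar} and Theorem~\ref{thm:zar}, a transitive pair gives a
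$\Lambda$-cover. The bijection $(a,\lambda)\mapsto(a,\lambda+t(a))$ carries
$X(R,z)$ to $X(R,z+dt)$. Every isomorphism has this form, and
$C_0(R)=C_0(U;\Lambda^\vee)$. It therefore suffices to show that each
$\Lambda$-cover $X$ on the set $U\times\Lambda$ equals $X(R,z)$ for exactly one
transitive $(R,z)$.

\emph{Existence.} Let $A$ be adapted to $X$. The graphs of the action are
horizontal, so $A\in C^1(U;\Lambda)$. An element $g\in K$ acts on the fibre
over $a\in U(\Omega)$ as translation by some $g(a)\in\Lambda$. For $\eta$
generic in $W$, define
\[ R(W)=\Big\{\sum\chi_iu_i:\ \sum\chi_i\big(g(u_i(\eta))\big)=0
\text{ for all }g\in K\Big\}. \]
Conditions (R1) and (R3) are clear. By duality $K$ acts on $X^*_{u(\eta)}$
through exactly the group $H_u$. Lifts commute with $\Lambda$. So all fibres of
a horizontal relation are unions of $H_u$-cosets, and all fibres of a simple
relation are single cosets.

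Fix a simple relation $Y$ over the \'etale cover $W_0$ of
Proposition~\ref{prop:etale}. Given $f:W'\to W$, pull $Y$ back to a component
of $W'\times_WW_0$. The generic fibre is a $K$-invariant coset of $H_u$, so
$H_{uf}\subseteq H_u$. This is (R2). For $D=\sum\chi_iu_i\in R(W)$, let $s(w)$
be the value of $\sum\chi_i(\lambda_i)$ on the coset $Y_w$. As $Y$ is parallel,
\[ A(D_*\gamma)=s(\gamma(1))-s(\gamma(0)) \]
for paths $\gamma$ in $W_0$. Simplices in $W$ lift to $W_0$, so the restriction
$z$ of $A$ to $C_1(R)$ is a cocycle.

We have $A\in\Aa(R,z)$, and the fibres of $A$-parallel relations over smooth
irreducible varieties are unions of $H_u$-cosets. By Lemma~\ref{lem:abpar}, $A$
and $\Aa(R,z)$ have the same parallel relations over these varieties. Hence
$(R,[z])$ is transitive and, by de Jong's theorem, $X=X_A=X(R,z)$.

\emph{Uniqueness.} Suppose that also $X=X(R',z')$, with associated objects
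$H'_u$, $z'_u$, $P'_u$. A connected component $W_1$ of $P'_u$ is a finite
\'etale cover of $W$. Over it there is a tautological $\Aa(R',z')$-parallel
relation $Y'$ whose fibres are single $H'_u$-cosets. By
Lemma~\ref{lem:compare} it is horizontal, so $H_u\subseteq H'_u$. By the same
lemma the simple relation $Y$ becomes $\Aa(R',z')$-parallel after a dominant
base change, so $H'_u\subseteq H_u$. Thus $R=R'$. Being horizontal, $Y'$ is
$A$-parallel. So $z_u=z'_u$ on paths in $W_1$, hence on paths in $W$, and
$z=z'$.
\end{proof}

The varieties $W$ in this classification cannot be restricted to curves. The
following example uses a valuation to colour points, an idea familiar from
Hales and Straus \cite{HS}.

\begin{proposition}\label{prop:surface}
There is a complete Zariski double cover of $\Pp^1$ whose structure is not
generated by the field together with the closed sets of dimension at most one.
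\end{proposition}

\begin{proof}
Extend the $2$-adic valuation to $\C$, with residue field $\kappa$ and
reduction map $\red:\Pp^1(\C)\to\Pp^1(\kappa)$. Let $R(W)$ consist of the
$D=\sum u_i$ for which the divisor $\sum\red(u_i(w))$, taken modulo $2$, does
not depend on $w$. Conditions (R1) and (R2) are clear. This divisor is locally
constant in the valuation topology, in which non-empty Zariski open sets are
dense, and (R3) follows. Since $\id\notin R(\Pp^1)$, the pair $(R,0)$ is
transitive. Let $X=X(R,0)$.

Consider the surface $W\cong\mathbb G_m^2$ given by
\[ x_1+x_2+x_3+x_4=0,\qquad (x_1+x_2)(x_1+x_3)(x_2+x_3)=2 . \]
Its points are the ordered quadruples of roots of the polynomials
$x^4+ax^2+2x+b$. Divide such a polynomial by whichever of $1,a,b$ has least
valuation. The reduction is a non-zero polynomial in $x^2$, hence a square as a
binary quartic form. So the formal sum of the four maps $x_i$ lies in $R(W)$.
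At a generic point of $W$, any two of the $x_i$ are algebraically independent.

Let $L$ be the algebraic closure of $\C(x_1)$ in $\Omega$. As
$\id\notin R(\Pp^1)$, some $g\in K$ has $g(x_1)\neq0$. Let $g'$ agree with $g$
over $\Pp^1(L)$ and be the identity elsewhere. A point of a one-dimensional
closed set lies over a field of transcendence degree at most one, which either
is contained in $L$ or meets $L$ in $\C$. So $g'$ preserves all such sets. But
$\sum g'(x_i)\neq0$, so $g'\notin K$.
\end{proof}

\section{Non-definability in the theory $\ACF_0$}

Let $\Gamma$ be an infinite group acting freely on $U$ by automorphisms. Let
$R_\Gamma(W)$ consist of the $D$ whose coefficients add up to zero on each
$\Gamma$-orbit of non-constant morphisms. This is a relation module, generated
by the constants and the elements $\chi\cdot(\tau u)-\chi u$ with
$\tau\in\Gamma$. Every pair $(R_\Gamma,c)$ is transitive. We write $H^*_\Gamma$
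for equivariant cohomology. Since the action is free, it is computed by the
$\Gamma$-invariant singular cochains.

\begin{theorem}\label{thm:acf}
There is an exact sequence
\[ H^1_\Gamma(U;\Lambda)\to H^1(U;\Lambda)\to H^1(R_\Gamma)
\xrightarrow{\ \partial\ }H^2_\Gamma(U;\Lambda)\to H^2(U;\Lambda), \]
where $\partial[z]$ is the class of the curvature $dA$ for any
$A\in\Aa(R_\Gamma,z)$. The cover $X(R_\Gamma,z)$ is interpretable in an
algebraically closed field if and only if $\partial[z]=0$.
\end{theorem}

\begin{proof}
Let $J_*$ be the kernel of the map from $C_*(U;\Lambda^\vee)$ to its
$\Gamma$-coinvariants. The complex $C_*(R_\Gamma)$ is spanned by $J_*$ and the
constant simplices. So $C_*(R_\Gamma)/J_*$ is a direct sum of chain complexes
of a point, and $H_1(J_*)=H_1(C_*(R_\Gamma))$. The sequence is now the long
exact cohomology sequence of the inclusion $J_*\subseteq C_*(U;\Lambda^\vee)$.

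If $\partial[z]=0$, then $\Aa(R_\Gamma,z)$ contains a flat connection. All
closed sets of $X=X(R_\Gamma,z)$ are then Zariski closed in the powers of an
algebraic curve, so $X$ is definable in $\C$.

Conversely, suppose that $X$ is interpretable in an algebraically closed
field. By \cite[Theorem 4.15]{Po} and elimination of imaginaries, we may assume
that $X$ is a constructible set over $\C$ and that all its definable sets are
constructible. Over a cofinite subset of $U$ it is then an \'etale
$\Lambda$-torsor $E$.

Fix $\tau\neq1$ in $\Gamma$. For $u=(\id,\tau)$ the group $H_u$ is the diagonal
of $\Lambda^2$. So over a connected finite \'etale Galois cover $q:U_0\to U$
there is a simple relation $Y$ whose fibres are isomorphisms of torsors
$X_{q(w)}\to X_{\tau q(w)}$. Being constructible, $Y$ is generically an
algebraic isomorphism $q^*E\cong q^*\tau^*E$. As $q$ is \'etale, $E$ has the
same local monodromy at $a$ and at $\tau a$ for all $a\in U$. The orbits of
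$\Gamma$ are infinite, so all these monodromies vanish and $E$ extends over
$U$. Identify $X$ with $E$ on the remaining fibres too. Let $A^0$ be the flat
connection of $E$, take $A\in\Aa(R_\Gamma,z)$, and put $B=A-A^0$.

The algebraic isomorphism extends over $U_0$. It gives an $A^0$-parallel
relation which differs from the $A$-parallel relation $Y$ at finitely many
points. Their difference is a finitely supported function
$\tilde t:U_0\to\Lambda$ with
\[ d\tilde t=q^*(\tau^*B-B). \]
A finitely supported function on a connected curve is determined by its
coboundary. So $\tilde t$ is Galois invariant, and $\tau^*B-B=dt_\tau$ for a
unique finitely supported $t_\tau:U\to\Lambda$. Put $t_1=0$. Uniqueness gives
$t_{\tau\rho}=t_\tau\circ\rho+t_\rho$. For $a$ in a set of representatives of
the orbits, define $t(\rho a)=t_\rho(a)$. Then $t_\tau=t\circ\tau-t$, so $B-dt$
is $\Gamma$-invariant. Since $dA=d(B-dt)$, we have $\partial[z]=0$.
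\end{proof}

\begin{remark}\label{rem:examples}
Let $U=\C/L$ for a discrete subgroup $L$, so that $U$ is the affine line,
$\mathbb G_m$ or an elliptic curve. Let $\Gamma=\tilde\Gamma/L$ be an infinite
finitely generated group of translations. Then
$H^2_\Gamma(U;\Lambda)=\Hom(\bigwedge^2\tilde\Gamma,\Lambda)$, and the
obstructions which occur are the alternating forms vanishing on $L\times L$.
For $L=0$ and $\tilde\Gamma\cong\Z^2$ these give the Heisenberg covers of
\cite{HZ,Zil2}. For $L=0$ and $\tilde\Gamma\cong\Z$ there is a single cover,
and it is interpretable in $\C$. For $U=\mathbb G_m$, $\Gamma=q^\Z$ and
$\Lambda=\mu_N$, we get $H^1(R_\Gamma)\cong\mu_N$ with $\partial$ injective. So
there are exactly $N$ covers, and $N-1$ of them are not interpretable in an
algebraically closed field. In these the shift $X_a\to X_{qa}$ depends on a
choice of $N$-th root of $a$. They are the multiplicative counterparts of the
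oscillator of \cite{SSZ}.
\end{remark}

\end{document}
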